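\documentclass[10pt]{amsart}

\usepackage{amssymb, amsmath, amsthm, amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{rems}[theorem]{Remarks}

\newcommand{\HH}{\mathrm{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\arrow}{\rightarrow}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Gal}{Gal}

\title[Klein's resolvent problem]{Klein's resolvent problem with abelian accessory irrationalities}
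\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the general equation of degree $n \geq 7$ cannot be reduced to one parameter by adjoining radicals of rational functions of its coefficients and of the square root of its discriminant, whatever their number and their exponents. By a classical theorem of Klein, one such radical suffices for $n = 5$.
\end{abstract}

\section{Introduction}

A polynomial equation over a field $L \supset \bC$ is said to reduce to one parameter if some Tschirnhaus transformation defined over $L$ brings its coefficients into a field of transcendence degree at most one over $\bC$. Its roots can then be computed by evaluating a single algebraic function of one variable. The basic example to consider is the general equation
\[ x^n + a_1 x^{n-1} + \cdots + a_n = 0. \]
We regard it as an equation over the field $K_n = \bC(a_1, \dots, a_n)(\sqrt{\Delta})$, where $\Delta$ is the discriminant, so that its Galois group is the alternating group $A_n$. For $n \geq 5$ it does not reduce to one parameter over $K_n$, by a theorem of Kronecker and Klein. The answer may change if one first adjoins auxiliary quantities, which Klein called accessory irrationalities. Hence the following question.

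\begin{prob}[The resolvent problem, cf. \cite{Klein05, Cheb34, FKW}]\label{resolvent}
For which $n$, and with which accessory irrationalities, does the general equation of degree $n$ reduce to one parameter?
\end{prob}

If the accessory irrationalities are themselves allowed to be arbitrary superpositions of algebraic functions of one variable, this is the first case of the algebraic form of Hilbert's thirteenth problem \cite{Hilbert27, Brauer75, AS76}. No algebraic function is known which is not such a superposition, see \cite{FW19}.\\

Negative answers to problem \ref{resolvent} have been obtained when no accessory irrationality is allowed \cite{BR97}, when its degree is prime to a given prime \cite{RY00}, and when its degree is bounded \cite{FW25}. There are also results on restricted kinds of superpositions, in which division is forbidden \cite{Lin76, Abh97}. A general framework for these questions is set up in \cite{FKW}.\\

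None of these results covers the most classical accessory irrationalities, namely radicals of rational functions taken in unlimited number. Together they generate the maximal abelian extension $K_n^{\ab}$ of $K_n$. The solution of the quintic by the icosahedron shows that they can make a difference:

\begin{theorem}[Klein, \cite{Klein84}]
The general equation of degree $5$ reduces to one parameter over a quadratic extension of $K_5$.
\end{theorem}

We show that this phenomenon has disappeared by degree seven.

\begin{theorem}[Main result]\label{main}
For $n \geq 7$, the general equation of degree $n$ does not reduce to one parameter over $K_n^{\ab}$.
\end{theorem}

\begin{rems}
\begin{enumerate}
\item We prove a more general statement, theorem \ref{precise}, which applies to the generic extension of every non-abelian finite simple group except the six smallest.
\item Lower bounds on the number of parameters are usually drawn from inertia groups of valuations, as in \cite{BR97, RY00}. This source of information is lost here: by Abhyankar's lemma, the splitting field becomes unramified over $K_n^{\ab}$ at every valuation which is trivial on $\bC$.
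\item Theorem \ref{main} settles the abelian case of problem \ref{resolvent} in every degree except $n = 6$, which our method leaves open. We do not treat radicals nested without restriction, and we do not prove that any equation has resolvent degree greater than one.
\end{enumerate}
\end{rems}

When $n$ is larger, an arbitrary auxiliary equation of bounded degree may be solved before the radicals are extracted (cf. section \ref{section_bounded}):

\begin{theorem}\label{main_bounded}
Let $K'$ be an extension of $K_n$ of degree $d$. If $n \geq 14 \cdot d^2$, then the general equation of degree $n$ does not reduce to one parameter over $(K')^{\ab}$.
\end{theorem}

The closest earlier work is that of Farb and Wolfson \cite{FW25}, where the whole accessory extension has bounded degree. In the language of superpositions, our two theorems read as follows.

\begin{cor}\label{superposition}
Let $L$ be the field $K_n^{\ab}$ of theorem \ref{main} or the field $(K')^{\ab}$ of theorem \ref{main_bounded}. Let $L_1$ be generated over $L$ by the algebraic closures of the fields $\bC(u)$, $u \in L$, and let $L_2$ be the maximal solvable extension of $L_1$. Then the general equation of degree $n$ still has Galois group $A_n$ over $L_2$.
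\end{cor}

Thus no formula for the septic consists of a layer of radicals over $K_7$, then a layer of arbitrary algebraic functions of one variable, then any number of layers of radicals, with rational operations in between.\\

The proofs use holomorphic one-forms. A reduction to one parameter yields a branched cover of the space of roots which maps equivariantly to a curve, and so carries one-forms on which $A_n$ acts non-trivially. We decompose these forms under the covering group. Each eigenspace spans a large subspace of the cotangent space at a general point (section \ref{section_rank}). In an exterior product of eigenforms, the fractional orders of vanishing along the branch divisor add up, whereas the logarithmic pole is counted only once. If the vanishing outweighs the pole on a very free rational curve, one reaches a contradiction (section \ref{section_log}). To find a character for which this happens, we show by an intersection computation that the relevant characters are nearly equidistributed (section \ref{section_corr}).\\
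Several ingredients are classical. Eigenforms on cyclic covers go back to de Franchis, see \cite{CC93}, and their description by logarithmic sheaves is taken from Esnault and Viehweg \cite{EV92}. The comparison of fractional orders with a simple pole is the principle behind the Reid--Tai criterion \cite{Tai82}, and averaging these orders over Galois conjugates is an idea found in the work of Koll\'ar and Larsen on quotients of abelian varieties \cite{KL09}. The computation of section \ref{section_corr} is of the kind used by Mumford for his gap principle \cite{Mum65}.

\subsection{Notations}
All fields and subfields contain $\bC$, and groups act on them by $\bC$-automorphisms. The algebraic extensions of a given field are taken inside a fixed algebraic closure. Varieties are complex and irreducible, and representations are complex and finite-dimensional. A group acting on a variety acts on differential forms by $h \cdot \omega = (h^{-1})^* \omega$. The distance from a real number $\theta$ to the nearest integer is written $\| \theta \|$. The letter $G$ always stands for a non-abelian finite simple group.

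\section{Essential dimension}

We first translate problem \ref{resolvent} into Galois theory, following Buhler and Reichstein \cite{BR97}, and fix the geometric setting of the paper.

\subsection{Definitions}

\begin{defn}
The essential dimension $\ed(M/K)$ of a finite Galois extension $M/K$ is the least transcendence degree over $\bC$ of a subfield of $M$ which is stable under $\Gal(M/K)$ and on which this group acts faithfully. Given an algebraic extension $L$ of $K$, we say that $M/K$ reduces to one parameter over $L$ if $\ed(ML/L) \leq 1$.
\end{defn}

For the splitting field of an equation, this is the notion used in the introduction. The essential dimension $\ed(G)$ of the group $G$ is $\ed(\bC(V)/\bC(V)^G)$, where $V$ is any faithful representation; it does not depend on $V$ \cite{BR97}. In particular, the splitting field of the general equation over $K_n$ has essential dimension $\ed(A_n)$.

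\begin{theorem}\label{known_ed}
\begin{enumerate}
\item (Buhler--Reichstein, \cite{BR97}) The number $\ed(A_n)$ is a non-decreasing function of $n$, and $\ed(A_n) \geq 2 \lfloor n/4 \rfloor$.
\item (Duncan, \cite{Dun10}) One has $\ed(A_7) = 4$.
\item (Beauville, \cite{Bea14}) If $\ed(G) \leq 3$, then $G$ is one of $A_5$, $\PSL_2(7)$, $A_6$, $\PSL_2(11)$.
\end{enumerate}
\end{theorem}

The last two statements rest on Prokhorov's classification \cite{Pro12}.

\begin{lem}\label{ed_rep}
Let $M/K$ be Galois with group $G$. Then $\ed(M/K) \leq \dim V$ for every non-trivial irreducible representation $V$ of $G$.
\end{lem}

\begin{proof}
By the normal basis theorem, $M$ contains a copy of $V$. The subfield which it generates is stable under $G$, and the action on it is faithful because $G$ is simple.
\end{proof}

\begin{lem}\label{faithful}
Let $H$ be a finite group, and let $G \times H$ act on a field $F$. If $G$ acts non-trivially on $F$, then it acts faithfully on $F^H$.
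\end{lem}

\begin{proof}
Otherwise $G$ acts trivially on $F^H$. By Galois theory, each element of $G$ then acts on $F$ as some element of $H$, hence commutes with the action of $G$. The image of $G$ in the automorphism group of $F$ is therefore abelian, so it is trivial.
\end{proof}

\subsection{The geometric setting}\label{setting}
Let $Y$ be a smooth projective rationally connected variety with a faithful action of $G$. Put $M = \bC(Y)$ and $K = M^G$. For the general equation of degree $n \geq 5$, one takes $G = A_n$ permuting the factors of $Y = (\bP^1)^n$, so that $K = K_n$.

Let $N/K$ be a finite Galois extension with group $H$ such that $M \cap N = K$. Then $\Gal(MN/K) = G \times H$. Let $Y'$ be the normalization of $Y$ in $MN$, and let $B \subset Y$ be the branch divisor of $Y' \arrow Y$. We choose a $G \times H$-equivariant projective resolution $X \arrow Y'$ which is an isomorphism over the smooth locus, and call $\pi : X \arrow Y$ the resulting map.

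Over $Y^{\circ} := Y - \mathrm{Sing}(B)$, the variety $Y'$ is smooth and $\pi$ is the quotient by $H$. Near a point above $B \cap Y^{\circ}$, there are analytic coordinates in which
\begin{equation}\label{local}
\pi(z, y_2, \dots, y_m) = (z^e, y_2, \dots, y_m).
\end{equation}
These notations are in force in sections \ref{section_rank}, \ref{section_log} and \ref{section_corr}.

\section{The rank of a space of one-forms}\label{section_rank}

\begin{defn}
Let $U \subset \HH^0(X, \Omega^1_X)$ be a subspace. For $x \in X$, let $\rk_x U$ be the dimension of the image of the evaluation map $U \arrow T_x^* X$. The rank $\rk U$ is the maximum of these numbers. It is attained on a dense Zariski-open set.
\end{defn}

\begin{prop}\label{rank_ed}
Let $U \simeq V \otimes W$ be an irreducible subrepresentation of $\HH^0(X, \Omega^1_X)$ under $G \times H$, where the representation $V$ of $G$ is non-trivial. Then $\rk U \geq \ed(M/K)$.
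\end{prop}

\begin{proof}
Put $r = \rk U$. Sending $x$ to the kernel of $U \arrow T_x^* X$ defines an equivariant rational map $\gamma$ from $X$ to a Grassmannian of $U$. Let $\Gamma$ be the closure of its image.

We claim that $\dim \Gamma \leq r$. The forms in $U$ are closed, so near a general point their primitives define a holomorphic map $\Phi$ to $U^{\vee}$ of constant rank $r$. Locally, the image of $\Phi$ is a submanifold of dimension $r$, and $\gamma(x)$ is the annihilator of its tangent space at $\Phi(x)$. Thus $\gamma$ factors locally through this submanifold, and the claim follows.

Suppose that $G$ acts non-trivially on $\Gamma$. By lemma \ref{faithful} it acts faithfully on $\bC(\Gamma)^H$, which is a subfield of $\bC(X)^H = M$. Hence $\ed(M/K) \leq r$.

Suppose that $G$ acts trivially on $\Gamma$. For general $x$, the subspace $\gamma(x)$ is then stable under $G$, so $U / \gamma(x)$ is a non-zero sum of copies of $V$. Hence $r \geq \dim V \geq \ed(M/K)$ by lemma \ref{ed_rep}.
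\end{proof}

The next statement is obvious when $W$ is a character. It is needed only in section \ref{section_bounded}.

\begin{prop}\label{rank_slices}
Let $U \simeq V \otimes W$ be as above, and put $d = \dim W$. There is a dense Zariski-open set $X^{\circ} \subset X$ such that
\[ \rk_x (V \otimes w) \geq \frac{\rk U}{d} - (d-1) \]
for all $x \in X^{\circ}$ and all non-zero $w \in W$.
\end{prop}

\begin{proof}
Let $\bP(W)$ be the space of lines in $W$, and consider the closed sets
\[ Z^{\rho} = \{ (x, [w]) \in X \times \bP(W) \; | \; \rk_x (V \otimes w) \leq \rho \}. \]
Take the least $\rho$ for which $Z^{\rho}$ maps onto $X$, and let $X^{\circ}$ be the complement of the image of $Z^{\rho - 1}$. We have to show that $\rk U \leq d \cdot (\rho + d - 1)$. Since $W$ is irreducible, it is spanned by $d$ translates under $H$ of any non-zero vector, and translation preserves the rank. So it suffices to find one $w_0 \neq 0$ with
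\begin{equation}\label{slice_bound}
\rk (V \otimes w_0) \leq \rho + d - 1.
\end{equation}

Let $Z$ be an irreducible component of $Z^{\rho}$ which maps onto $X$, and let $S$ be its image in $\bP(W)$. Over a dense open set $S^{\circ} \subset S$, the fibres $Z_w \subset X$ are reduced, have the same homology class, and have pure dimension
\[ k = \dim Z - \dim S \geq \dim X - (d-1). \]
If $k \leq \rho$, then $\dim X \leq \rho + d - 1$ and (\ref{slice_bound}) is clear. Assume $k > \rho$. Fix $[w_0] \in S^{\circ}$ and a K\"ahler form $\kappa$ on $X$, and let $\omega$ be an exterior product of $\rho + 1$ elements of $V \otimes w_0$. The integral
\[ \int_{Z_w} \omega \wedge \overline{\omega} \wedge \kappa^{k - \rho - 1} \]
does not depend on $[w] \in S^{\circ}$, and it is zero for $w = w_0$. Up to a constant factor the integrand is semi-positive, and it vanishes only where the restriction of $\omega$ does. Therefore $\omega$ restricts to zero on the smooth locus of every $Z_w$ with $[w] \in S^{\circ}$.

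A general point $x \in X$ is a smooth point of such a fibre. At this point, the restrictions of the forms in $V \otimes w_0$ to $T_x Z_w$ span a space of dimension at most $\rho$. As $T_x Z_w$ has codimension at most $d-1$ in $T_x X$, we get (\ref{slice_bound}).
\end{proof}

\section{Logarithmic forms along rational curves}\label{section_log}

\subsection{A family of test curves}\label{test_curves}
Since $Y$ is rationally connected, there is a family of morphisms $f_s : \bP^1 \arrow Y$, parametrized by a smooth variety, such that the bundles $f_s^* T_Y$ are ample and two general points of $Y$ lie on some $f_s(\bP^1)$, cf. \cite[IV.3]{Kol96}. We may take the evaluation map of this family to be smooth. A general member then avoids $\mathrm{Sing}(B)$ and is transverse to $B$, cf. \cite[II.3]{Kol96}. We shrink the family so that all members have these two properties.

The fibre product $R_s = \bP^1 \times_Y X$ is a smooth projective curve, possibly disconnected, on which $H$ acts with quotient $\bP^1$. Its homology class in $X$ does not depend on $s$. Moreover, given a proper closed subset of $X$, no component of a general $R_s$ maps into it. Indeed, every component maps onto $f_s(\bP^1)$, and these curves cover a dense subset of $Y$.

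For each $p \in f_s^{-1}(B)$, choose a point of $R_s$ above $p$. Its stabilizer in $H$ is cyclic. We denote its order by $e_p$, and by $h_p$ the generator which acts by $z \mapsto \exp(2 \pi i / e_p) \cdot z$ in the coordinates (\ref{local}).

\begin{defn}
Let $W$ be a representation of $H$ of dimension $d$. Write the eigenvalues of $h_p$ on $W$ as $\exp(-2 \pi i \theta_{p,j})$, with $0 \leq \theta_{p,j} < 1$ and $1 \leq j \leq d$. We set
\[ \theta_p(W) = \sum_j \theta_{p,j}, \qquad a(W) = \sum_p \theta_p(W), \qquad b(W) = \# \{ p \; | \; \theta_p(W) \neq 0 \}. \]
\end{defn}

The conjugacy class of $h_p$ depends only on the component of $B$ containing $f_s(p)$, so $a(W)$ and $b(W)$ do not depend on $s$.

\subsection{The basic inequality}

\begin{prop}\label{inequality}
Let $V \otimes W \subset \HH^0(X, \Omega^1_X)$ be an irreducible subrepresentation, and put $d = \dim W$. Let $\rho \geq 1$ be an integer such that $\rk_x (V \otimes w) \geq \rho$ for all non-zero $w \in W$ and all $x$ in a dense Zariski-open set $X^{\circ} \subset X$. Then
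\[ \frac{\rho}{d} \cdot a(W) < b(W). \]
\end{prop}

\begin{proof}
Take a general member $f = f_s$ of the family, and write $R = R_s$. Let $\Sigma \subset \bP^1$ be the reduced divisor formed by the $b(W)$ points where $\theta_p(W) \neq 0$.

Let $\cE$ be the sheaf on $\bP^1$ whose local sections are the $H$-equivariant meromorphic maps $\sigma$ from $R$ to $W$ which have poles of order less than $e_p$ above each $p \in f^{-1}(B)$, and no other poles. By transversality, $z$ is a local coordinate on $R$ at the chosen point above $p$, and $t = z^{e_p}$ is a local coordinate on $\bP^1$. If $(w_j)$ is a basis of eigenvectors of $h_p$, the sections $z^{-e_p \theta_{p,j}} \cdot w_j$ form a local basis of $\cE$. Thus $\cE$ is a vector bundle of rank $d$. A non-zero vector of the trivial representation $(\det W)^{\otimes |H|}$ defines a section of $(\det \cE)^{\otimes |H|}$ with divisor $|H| \cdot \sum_p \theta_p(W) \cdot p$, whence
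\[ \deg \cE = a(W). \]

Let $v \in V$ and let $\sigma$ be a local section of $\cE$. For $x \in R$, evaluate the one-form $v \otimes \sigma(x)$ at the image of $x$ in $X$. The resulting field of covectors is invariant under $H$, so it comes from a meromorphic section $\alpha_v(\sigma)$ of $f^* \Omega^1_Y$, which is holomorphic outside $f^{-1}(B)$. Let us look at it near a point $p \in f^{-1}(B)$.

A holomorphic one-form on $X$ has holomorphic coefficients in the frame $dt/t$, $dy_2, \dots, dy_m$. The coefficients of $\alpha_v(\sigma)$ in this frame therefore have poles of order less than $e_p$ in $z$. They are functions of $t = z^{e_p}$, so they are holomorphic. In other words, $\alpha_v(\sigma)$ is a section of $f^* \Omega^1_Y(\log B)$. If $p \notin \Sigma$, more is true. In that case $\sigma$ is a holomorphic function of $t$, and the forms in $V \otimes W$ are invariant under $h_p$, hence are locally pull-backs of holomorphic forms on $Y$. So $\alpha_v(\sigma)$ is a holomorphic section of $f^* \Omega^1_Y$ near $p$.

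The bundle $\cE$ is a sum of line bundles, and one of them, say $\cL$, has degree at least $a(W)/d$. Choose an unramified point $x \in R$ mapping to $X^{\circ}$. The fibre of $\cL$ determines a line $\bC w \subset W$ at $x$. By assumption, there are $v_1, \dots, v_{\rho} \in V$ such that the forms $v_j \otimes w$ are linearly independent at this point. An exterior product of logarithmic one-forms has at most a simple pole, so $\alpha_{v_1} \wedge \cdots \wedge \alpha_{v_{\rho}}$ is a non-zero morphism
\[ \cL^{\otimes \rho} \arrow f^* \Omega^{\rho}_Y \otimes \cO_{\bP^1}(\Sigma). \]
Since $f^* T_Y$ is ample, $f^* \Omega^{\rho}_Y$ is a sum of line bundles of negative degree. It follows that $\rho \cdot \deg \cL < b(W)$.
\end{proof}

\section{Conjugate maps to a curve}\label{section_corr}

Proposition \ref{inequality} says that the numbers $\theta_p$ are small on average. We now show that a map to a curve pushes them in the opposite direction.

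\subsection{Correspondences}
Holomorphic one-forms on a smooth projective curve carry the hermitian product $\langle \alpha, \beta \rangle = i \int \alpha \wedge \overline{\beta}$. The following formula is standard, and we include its proof to fix the normalization.

\begin{lem}\label{self_intersection}
Let $C$ be a smooth projective curve. Let $R$ be a smooth projective curve, possibly disconnected, with two maps $\varphi, \psi : R \arrow C$ of total degree $\delta$. Put $D = (\varphi, \psi)_* R$. If $(\alpha_j)$ is an orthonormal basis of $\HH^0(C, \Omega^1_C)$, then on $C \times C$
\[ D^2 = 2 \delta^2 - 2 \sum_{j,k} \left| \langle \psi^* \alpha_j, \varphi^* \alpha_k \rangle \right|^2. \]
\end{lem}

\begin{proof}
The space $\HH^{1,1}(C \times C)$ is the orthogonal sum of the plane spanned by the two fibres and of the space with basis the classes $\xi_{jk} = i \cdot \mathrm{pr}_2^* \alpha_j \wedge \mathrm{pr}_1^* \overline{\alpha_k}$ and their conjugates. The component of $D$ in the plane has square $2 \delta^2$. The only non-zero products between the other basis vectors are $\xi_{jk} \cdot \overline{\xi_{jk}} = -1$. So the second component of the real class $D$ has square $-2 \sum |D \cdot \xi_{jk}|^2$, and $D \cdot \xi_{jk} = \langle \psi^* \alpha_j, \varphi^* \alpha_k \rangle$.
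\end{proof}

\subsection{A measure on the characters}
If $G$ acts on a smooth projective curve $C$, we denote by $P(C)$ the sum of the non-trivial isotypic components of $\HH^0(C, \Omega^1_C)$.

\begin{lem}\label{genus}
If $G$ acts faithfully on $C$ and $G \not\simeq A_5$, then $C$ has genus at least $2$ and $\dim P(C) \geq 1 + |G|/84$.
\end{lem}

\begin{proof}
The only non-abelian finite simple group acting faithfully on $\bP^1$ is $A_5$, and finite groups acting faithfully on a curve of genus one are solvable. So the genus $g$ of $C$ is at least $2$. Let $g_0$ be the genus of $C/G$, so that $\dim P(C) = g - g_0$. If $g_0 = 0$, the assertion is Hurwitz's bound. If $g_0 \geq 1$, the Riemann--Hurwitz formula gives both $g - 1 \geq |G| (g_0 - 1)$ and $g - 1 \geq |G|/4$. Then $g - g_0 \geq (g-1)(1 - 1/|G|) \geq (|G| - 1)/4$, which is more than needed.
\end{proof}

\begin{prop}\label{measure}
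Assume that $H$ is abelian. Let $\varphi : X \arrow C$ be a $G$-equivariant surjective morphism to a smooth projective curve with $q := \dim P(C) > 0$. Assume that $(\varphi, \varphi \circ h) : X \arrow C \times C$ is surjective for every $h \neq 1$ in $H$. Then there is a probability measure $\mu$ on the set of characters of $H$ with the following properties.
\begin{enumerate}
\item If $\mu(\chi) > 0$, then $V \otimes \chi$ occurs in $\HH^0(X, \Omega^1_X)$ for some non-trivial irreducible representation $V$ of $G$.
\item For every $h \neq 1$, one has $\left| \sum_{\chi} \mu(\chi) \chi(h) \right| \leq q^{-1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R = R_s$ be one of the curves of section \ref{test_curves}, and let $\delta$ be the total degree of $\varphi$ on $R$. We first check that $\delta > 0$. Take a non-constant $u \in \bC(C)$. The elementary symmetric functions of the $u \circ \varphi \circ h$, $h \in H$, are rational functions on $Y$, and one of them is non-constant. If $\delta$ were zero, this function would be constant along the general curve $f_s(\bP^1)$. This is impossible, since these curves join two general points of $Y$.

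Let $\alpha_1, \dots, \alpha_q$ be an orthonormal basis of $P(C)$, and write $\varphi^* \alpha_j = \sum_{\chi} \omega_{j, \chi}$ with $h \cdot \omega_{j,\chi} = \chi(h) \, \omega_{j,\chi}$. Eigenforms with different characters have orthogonal restrictions to $R$. Hence
\[ \mu(\chi) = \frac{1}{q \delta} \sum_{j=1}^q \langle \omega_{j,\chi}, \omega_{j,\chi} \rangle_R \]
defines a probability measure. Property $(1)$ holds because $\alpha_j \mapsto \omega_{j,\chi}$ extends to a $G$-equivariant linear map on $P(C)$.

Let $h \neq 1$. The class of $D = (\varphi, \varphi \circ h)_* R$ is nef. Indeed, the preimage in $X$ of a curve of $C \times C$ is a proper closed subset, so for general $s$ it contains the image of no component of $R_s$. In particular $D^2 \geq 0$. The map $\varphi \circ h$ also has degree $\delta$ on $R$, and lemma \ref{self_intersection} gives
\[ \sum_{j=1}^q \left| \langle h^* \varphi^* \alpha_j, \varphi^* \alpha_j \rangle_R \right|^2 \leq \delta^2. \]
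On the other hand,
\[ \sum_{\chi} \mu(\chi) \, \overline{\chi(h)} = \frac{1}{q \delta} \sum_{j=1}^q \langle h^* \varphi^* \alpha_j, \varphi^* \alpha_j \rangle_R, \]
and $(2)$ follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{An elementary estimate}
Below, $\mathbf{P}$ and $\mathbf{E}$ denote probability and expectation.

\begin{lem}\label{fourier}
Let $\theta$ be a random variable with values in $\{ 0, \frac{1}{e}, \dots, \frac{e-1}{e} \}$. Suppose that $| \mathbf{E} (\exp (2 \pi i j \theta)) | \leq \eta := 0.18$ for every integer $j$ not divisible by $e$. Then
\[ \mathbf{E}(\theta) \geq \tfrac{1}{4} \cdot \mathbf{P}(\theta \neq 0). \]
\end{lem}

\begin{proof}
If $e \leq 4$, every non-zero value of $\theta$ is at least $1/4$. If $e = 5$, Fourier inversion shows that each value has probability at most $(1 + 4 \eta)/5 < 0.35$. Then $\mathbf{P}(\theta \geq 2/5) \geq 0.3$, and
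\[ \mathbf{E}(\theta) - \tfrac{1}{4} \cdot \mathbf{P}(\theta \neq 0) \geq - \tfrac{1}{20} \cdot 0.35 + \tfrac{3}{20} \cdot 0.3 > 0. \]

Assume now $e \geq 6$, and put $F(\theta) = \| \theta \| + \frac{1}{2\pi} | \sin 2 \pi \theta |$. For $0 \leq \theta \leq 1$ we have
\begin{equation}\label{minorant}
\theta \geq F(\theta) - \tfrac{1}{2 \pi} \sin 2 \pi \theta.
\end{equation}
This is an equality for $\theta \leq \frac{1}{2}$, and for $\theta \geq \frac{1}{2}$ it amounts to $| \sin 2 \pi \theta | \leq 2 \pi (\theta - \frac{1}{2})$. The Fourier expansion of $F$ is
\[ F(\theta) = \sum_{j \geq 1} c_j \cdot (1 - \cos 2 \pi j \theta), \]
where $c_j = \frac{2}{\pi^2 j^2}$ for $j$ odd and $c_j = \frac{2}{\pi^2 (j^2 - 1)}$ for $j$ even. These coefficients are positive, their sum is $\frac{1}{4} + \frac{1}{\pi^2}$, and
\[ \sum_{k \geq 1} c_{ke} \leq \frac{2}{\pi^2} \sum_{k \geq 1} \frac{1}{k^2 (e^2 - 1)} = \frac{1}{3 (e^2 - 1)} \leq \frac{1}{105}. \]
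Taking expectations in (\ref{minorant}), we obtain
\[ \mathbf{E}(\theta) \geq (1 - \eta) \left( \frac{1}{4} + \frac{1}{\pi^2} - \frac{1}{105} \right) - \frac{\eta}{2 \pi} = 0.2516\ldots > \frac{1}{4}. \qedhere \]
\end{proof}

\section{Proof of the main theorem}\label{section_main}

Theorem \ref{main} is a special case of the following statement.

\begin{theorem}\label{precise}
Let $G$ be a non-abelian finite simple group of order at least $2448$, acting faithfully on a smooth projective rationally connected variety $Y$. Put $M = \bC(Y)$ and $K = M^G$. If $\ed(M/K) \geq 4$, then $M/K$ does not reduce to one parameter over $K^{\ab}$.
\end{theorem}

Indeed, for $n \geq 7$ the group $A_n$ has order at least $2520$, and $\ed(A_n) \geq 4$ by theorem \ref{known_ed}. The same theorem shows that the hypotheses hold for $\bC(V)/\bC(V)^G$, with $V$ a faithful representation, unless $G$ is one of the six non-abelian simple groups of order less than $2448$. These are $A_5$, $\PSL_2(7)$, $A_6$, $\PSL_2(8)$, $\PSL_2(11)$ and $\PSL_2(13)$.

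\begin{proof}
As $G$ is perfect, $M \cap K^{\ab} = K$. Suppose that $M K^{\ab}$ contains a $G$-stable subfield $F$ of transcendence degree at most one on which $G$ acts faithfully. The transcendence degree is then exactly one. We may take $F$ finitely generated, so that $F \subset MN$ for a finite abelian extension $N/K$, with group $H$ say. We may also replace $F$ by its algebraic closure in $MN$.

We first arrange that the conjugates of $F$ are independent. Let $H_0 \subset H$ be the subgroup of elements which map $F$ to itself. By lemma \ref{faithful}, $G$ acts faithfully on $F^{H_0}$. If $F^{H_0}$ and $h(F^{H_0})$ generate a field of transcendence degree one, then they have the same algebraic closure in $MN$, which means that $h \in H_0$. Replacing $(F, N, H)$ by $(F^{H_0}, N^{H_0}, H/H_0)$, we may therefore assume that $F$ and $h(F)$ generate a field of transcendence degree two for every $h \neq 1$.

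We now use the setting of section \ref{setting} for this extension $N$. Let $C$ be the smooth projective curve with function field $F$. By lemma \ref{genus}, $C$ has genus at least $2$ and $q = \dim P(C) \geq 31$. The inclusion $F \subset \bC(X)$ thus defines a morphism $\varphi : X \arrow C$, and this morphism satisfies the hypotheses of proposition \ref{measure}. Let $\mu$ be the measure provided by that proposition.

Let $\chi$ be a character with $\mu(\chi) > 0$, and let $V \otimes \chi$ be a subrepresentation of $\HH^0(X, \Omega^1_X)$ with $V$ irreducible and non-trivial. Its rank is at least $\ed(M/K) \geq 4$ by proposition \ref{rank_ed}. Proposition \ref{inequality}, with $d = 1$ and $\rho = 4$, gives $a(\chi) < b(\chi)/4$. Hence
\begin{equation}\label{average_small}
\sum_{\chi} \mu(\chi) \, a(\chi) < \frac{1}{4} \sum_{\chi} \mu(\chi) \, b(\chi).
\end{equation}

On the other hand, fix $p \in f_s^{-1}(B)$, and regard $\theta_p(\chi)$ as a random variable with respect to $\mu$. If $e_p$ does not divide $j$, then $h_p^{-j} \neq 1$, so that
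\[ \left| \mathbf{E} \left( \exp (2 \pi i j \theta_p) \right) \right| = \Big| \sum_{\chi} \mu(\chi) \, \chi(h_p^{-j}) \Big| \leq \frac{1}{\sqrt{31}} < 0.18. \]
Lemma \ref{fourier} yields $\mathbf{E}(\theta_p) \geq \frac{1}{4} \mathbf{P}(\theta_p \neq 0)$. The sum of these inequalities over all $p$ contradicts (\ref{average_small}).
\end{proof}

\begin{rem}
By \cite{Pro12}, the group $A_8$ does not act faithfully on any rationally connected variety of dimension at most three. For $G = A_n$ with $n \geq 8$, the hypothesis $\ed(M/K) \geq 4$ is therefore automatic. Theorem \ref{precise} then applies to every equation with group $A_n$ whose splitting field is the function field of a rationally connected variety.
\end{rem}

\section{The case of a preliminary extension of bounded degree}\label{section_bounded}

We now let the covering group $H$ be arbitrary. The measure of section \ref{section_corr} is replaced by an average over Galois conjugates. This requires a larger essential dimension, but it applies to all one-forms, whether or not they come from a curve.

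\begin{lem}\label{one_sixth}
For every $e \geq 2$, the mean of $\| k/e \|$ over $k \in (\bZ/e\bZ)^{\times}$ is at least $1/6$.
\end{lem}

\begin{proof}
The case $e = 2$ is clear. The sum of $\| k/m \|$ over all $k \in \bZ/m\bZ$ is $\frac{m}{4}$ for $m$ even and $\frac{m}{4} - \frac{1}{4m}$ for $m$ odd. Let $\phi$ be Euler's function. By M\"obius inversion, the sum of $\| k/e \|$ over the units is $\phi(e)/4$ if $4$ divides $e$. If $e = e'$ or $e = 2e'$ with $e' \geq 3$ odd, this sum is
\[ \frac{\phi(e)}{4} \pm \frac{1}{4 e'} \prod_{\ell} (\ell - 1), \]
where $\ell$ runs over the primes dividing $e'$. The product is at most $\phi(e)$, so the mean is at least $\frac{1}{4} - \frac{1}{12}$.
\end{proof}

\begin{theorem}\label{bound_ed}
In the setting of section \ref{setting}, let $V \otimes W$ be an irreducible representation of $G \times H$ which occurs in $\HH^1(X, \bC)$, with $V$ non-trivial. Put $d = \dim W$. Then
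\[ \ed(M/K) \leq d \cdot (7d - 2). \]
\end{theorem}

\begin{proof}
For each of the $b(W)$ points $p$ with $\theta_p(W) \neq 0$, choose an eigenvalue $\exp(-2 \pi i \vartheta_p) \neq 1$ of $h_p$ on $W$. Let $m$ be the order of $G \times H$. By lemma \ref{one_sixth}, there is a unit $k$ modulo $m$ such that
\[ \sum_p \| k \vartheta_p \| \geq \frac{b(W)}{6}. \]
The representation $\HH^1(X, \bC)$ is defined over $\bQ$, so it contains the conjugate of $V \otimes W$ under the automorphism which raises $m$-th roots of unity to the power $k$. By Hodge symmetry, either this conjugate or the one given by $-k$ occurs in $\HH^0(X, \Omega^1_X)$. We thus find a subrepresentation $U \simeq V' \otimes W'$ of $\HH^0(X, \Omega^1_X)$, with $V'$ non-trivial and $\dim W' = d$, such that $b(W') = b(W)$ and
\[ a(W') \geq \frac{b(W')}{6}. \]

Suppose that $\ed(M/K) > d(7d-2)$. By propositions \ref{rank_ed} and \ref{rank_slices}, we have $\rk_x (V' \otimes w) > 6d - 1$ for all non-zero $w \in W'$ and all $x$ in a dense open set. Proposition \ref{inequality} with $\rho = 6d$ then gives $6 \cdot a(W') < b(W')$, a contradiction.
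\end{proof}

\begin{proof}[Proof of theorem \ref{main_bounded}]
Let $M$ be the splitting field of the general equation over $K = K_n$, and put $G = A_n$. Let $L/K'$ be a finite abelian extension, let $N$ be its Galois closure over $K$, and put $H = \Gal(N/K)$. Every non-abelian composition factor of $H$ is a subquotient of the symmetric group $S_d$, hence differs from $A_n$. It follows that $M \cap N = K$, and we may use the setting of section \ref{setting}. In particular, $M \cap (K')^{\ab} = K$.

Suppose that $M/K$ reduces to one parameter over $(K')^{\ab}$. Then for some $L$ as above, $ML$ contains the function field of a curve $C$ on which $G$ acts faithfully. By lemma \ref{genus}, the space $P(C)$ is non-zero. Its pull-back to $X$ is invariant under $H_0 = \Gal(N/L)$. Hence $\HH^0(X, \Omega^1_X)$ contains an irreducible representation $V \otimes W$ with $V$ non-trivial and $W^{H_0} \neq 0$.

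The subgroup $H_1 = \Gal(N/K')$ has index $d$ in $H$, and it acts on $W^{H_0}$ through the abelian group $H_1/H_0$. So $W$ contains a character of $H_1$, and $\dim W \leq d$ by Frobenius reciprocity. Theorem \ref{bound_ed} now gives $\ed(A_n) \leq 7d^2 - 2d$. But for $n \geq 14 d^2$, theorem \ref{known_ed} gives $\ed(A_n) \geq 2 \lfloor n/4 \rfloor \geq 7d^2 - 1$.
\end{proof}

\begin{proof}[Proof of corollary \ref{superposition}]
Let $M$ be the splitting field of the general equation. We have seen that $\Gal(ML/L) = A_n$. The extensions $L_1$ and $L_2$ are Galois over $L$, and $A_n$ is simple and non-abelian. So if the conclusion fails, then $M \subset L_1$. In that case $ML$ lies in a compositum $E = L F_1 \cdots F_r$, where $F_j$ is a finite Galois extension of $\bC(u_j)$ and $u_j \in L$.

The normal subgroups $\Gal(E/LF_j)$ of $\Gal(E/L)$ have trivial intersection. If all of them mapped onto the perfect group $A_n$, so would their iterated commutator subgroup, which lies in this intersection. Hence one of them has trivial image in $A_n$, that is, $ML \subset L F_j$ for some $j$. Restriction identifies $\Gal(LF_j/L)$ with $\Gal(F_j / F_j \cap L)$. Therefore $ML \cap F_j$ is a subfield of $ML$ of transcendence degree at most one, which is stable under $A_n$ and on which $A_n$ acts faithfully. This contradicts theorem \ref{main} or theorem \ref{main_bounded}.
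\end{proof}

\end{document}
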